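\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[left=2.5cm,right=2.5cm,top=2.7cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ai}{Ai}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\K}{\mathcal K}

\title[Concentration in high dimensions]{Optimality and stability of
balls for concentration in high-dimensional Paley--Wiener spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Donoho--Stark concentration problem for functions
band-limited to a ball, at every fixed concentration level and in all
sufficiently large dimensions $d$. Among measurable sets of a given
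volume, balls are the only optimal ones. The squared distance of a
function and a set from an optimal pair is at most $Cd^{1/3}$ times
the concentration deficit, and the order $d^{1/3}$ is sharp. The proof
replaces the frequency cutoff by a nearby multiplier for which a second
variation forces all locally optimal sets to be radial. The resulting
error is removed by a local estimate that is uniform in the dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The concentration problem}
We work in the space
\[
PW=\{f\in L^2(\R^d):\supp\widehat f\subset\{|\xi|\le1\}\},
\qquad
\widehat f(\xi)=(2\pi)^{-d/2}\int_{\R^d}f(x)e^{-ix\cdot\xi}\,dx.
\]
Which sets of a given volume can hold the largest share of the energy
of a function in $PW$? The natural candidate is the ball $B_r$, for
which this share is
\[
\lambda(r)=\max_{f\in PW,\ \|f\|_2=1}\int_{B_r}|f|^2\,dx.
\]
The maximizer is the first generalized prolate spheroidal function of
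Slepian \cite{Slepian}. We denote it by $\psi$. It is radial, and we
normalize it by $\|\psi\|_2=1$ and $\psi(0)>0$.

For $d=1$, Donoho and Stark \cite{DS89} conjectured that intervals are
optimal, and proved this for sets of small measure \cite{DS93}. Abreu
and Speckbacher \cite{AS} recently proved the conjecture, and Zelent
\cite{Zelent} showed that the inequality is stable. For the Gaussian
short-time Fourier transform, the corresponding theorems are due to
Nicola and Tilli \cite{NT} and to G\'omez, Guerra, Ramos and Tilli
\cite{GGRT}.

These methods do not carry over directly to $PW$ in several variables.
The argument of \cite{AS} is tied to entire functions of one variable.
That of \cite{NT} needs a pointwise lower bound for the Laplacian of
$\log|f|$, which band-limited functions do not satisfy. The Riesz
rearrangement inequality does not apply either, because the reproducing
kernel oscillates.

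\subsection{Motivation: the logarithmic Sobolev inequality}
In high dimensions, $\lambda(r)$ passes from $0$ to $1$ in a window of
width about $d^{1/3}$ around $r=d/2$. The following formal computation,
which the proofs do not use, suggests what happens in this window.
Suppose that $f(t\theta)\approx\psi(t)u(\theta)$, where
$u=\sum_\ell u_\ell$ is a normalized function on the sphere, expanded
in spherical harmonics. The degree $\ell$ costs about $\ell\lambda'(r)$
in concentration. The best set for $f$ has radius about
$r+\log|u(\theta)|$ in the direction $\theta$. The net loss against the
ball should therefore be
\[
\lambda'(r)\Bigl(\sum_\ell\ell\|u_\ell\|_2^2-\int|u|^2\log|u|\Bigr).
\]
The bracket is nonnegative by Beckner's logarithmic Sobolev inequality
\cite{Beckner}. One thus expects the ball to win, but only by a margin
of order $\lambda'(r)\asymp d^{-1/3}$.

\subsection{The main result}
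For $\|f\|_2=1$, $|E|=|B_r|$ and $x\in\R^d$, put
\[
\Delta(f,E)=\lambda(r)-\int_E|f|^2,
\qquad
d_x(f)=\min_{|\kappa|=1}\|f-\kappa\psi(\cdot-x)\|_2 .
\]

\begin{theorem}[Optimality and global stability]\label{thm:main}
For all $0<\lambda_-<\lambda_+<1$ there are $d_0$ and $C$ with the
following property. Let $d\ge d_0$ and
$\lambda_-\le\lambda(r)\le\lambda_+$. Then every measurable
$E\subset\R^d$ with $|E|=|B_r|$ and every $f\in PW$ with $\|f\|_2=1$
satisfy
\begin{equation}\label{eq:FK}
\int_E|f|^2\,dx\le\lambda(r).
\end{equation}
More precisely, there is $x\in\R^d$ such that
\begin{equation}\label{eq:main}
\Bigl(\frac{|E\triangle(B_r+x)|}{|E|}\Bigr)^2+d_x(f)^2
\le Cd^{1/3}\Delta(f,E).
\end{equation}
In particular, equality holds in \eqref{eq:FK} exactly when $E=B_r+x$
up to a null set and $f$ is a unimodular multiple of $\psi(\cdot-x)$.
\end{theorem}

The set $E$ is arbitrary, and any other frequency ball is covered by
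dilation and modulation. Inequality \eqref{eq:FK} is the analogue of
the theorem of \cite{AS}, and \eqref{eq:main} is the analogue of the
symmetric-difference estimate of \cite{Zelent}. We use neither of them,
and we know of no earlier result identifying the optimal sets in this
range. Section~\ref{sec:sharp} shows that the factor $d^{1/3}$ is of
the right order.

The theorem does not settle the problem for every $d$ and $r$. The
number $d_0$ is not explicit, and it depends on $\lambda_\pm$. By
monotonicity in the volume, the theorem does give
$\int_E|f|^2\le\lambda(r)+o(1)$ as $d\to\infty$, uniformly in all
$r>0$.

\subsection{Localization operators and the proof strategy}
Write $B=B_r$, $s=|B|$, $\lambda=\lambda(r)$, and
\[
\e=d^{-1/3},\qquad \nu=\frac d2-1,\qquad
\K=\Bigl\{\chi:\ 0\le\chi\le1,\ \int_{\R^d}\chi\le s\Bigr\}.
\]
Let $P$ be the orthogonal projection onto $PW$. We compare it with the
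Fourier multiplier
\[
m(\xi)=\exp\bigl(-e^{-\gamma}|\xi|^{d-2}\bigr),
\]
where $\gamma$ is Euler's constant. The letter $m$ also stands for the
operator. For a weight $\chi$, set
\[
\Lambda(\chi)=\|\sqrt\chi\,P\sqrt\chi\|
=\max_{f\in PW,\ \|f\|_2=1}\int\chi|f|^2,
\qquad
\Lambda_m(\chi)=\|\sqrt\chi\,m\sqrt\chi\|.
\]

Section~\ref{sec:ball} describes the spectrum for the ball.
Section~\ref{sec:approx} shows that local maximizers of $\Lambda_m$ on
$\K$ are radial, and that $\Lambda$ and $\Lambda_m$ differ by
$O(\e^2)$. This proves \eqref{eq:FK} with an error $O(\e^2)$, which is
smaller than the expected margin $\e$. Section~\ref{sec:local} uses
this approximate inequality to prove \eqref{eq:main} in a neighborhood
of the ball whose size does not depend on $d$. In
Section~\ref{sec:global} we maximize $\Lambda_m$ outside such a
neighborhood. The maximizer either lies on the boundary of the
neighborhood or is radial, and in both cases it loses a multiple of
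$\e$.

Two ideas are borrowed from other problems. Summing second variations
over conformal directions, after fixing a center of mass, follows
Frank and Lieb \cite{FL} and goes back to Hersch \cite{Hersch}. The
reduction of global stability to the boundary of a dimension-free
neighborhood is modeled on \cite{DEFFL}, where it is done with
rearrangement flows.

We assume throughout that $|r-d/2|\le A/\e$ for a fixed $A$, and that
$d$ is large. By Lemma~\ref{lem:ball}(a), this covers the range of
Theorem~\ref{thm:main}. Unless indicated otherwise, positive constants
$c,C$ depend only on $A$, and $o(\cdot)$ refers to $d\to\infty$,
uniformly in $r$.

\section{The ball in high dimensions}\label{sec:ball}

Let $\sigma$ be the uniform probability measure on
$\Sp=\Sp^{d-1}$, and let $\|\cdot\|_\Sp$ be the norm of $L^2(\sigma)$.
We identify $f\in L^2(\R^d)$ with its \emph{profile}
\[
f_t(\theta)=|\Sp|^{1/2}t^{(d-1)/2}f(t\theta),
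\qquad \|f\|_2^2=\int_0^\infty\|f_t\|_\Sp^2\,dt .
\]
With $w(t)=(t/r)^{d-1}$ we have $dx=(sd/r)\,w\,dt\,d\sigma$. Note that
$w\ge1+t-r$ for $t>r$, and $w\le e^{t-r}$ for $t<r$.

On profiles of harmonic degree $\ell$, the operator $P$ acts in the
variable $t$ as the projection $P_\ell$ on $L^2(0,\infty)$ with kernel
\[
K_\ell(t,t')=\sqrt{tt'}\int_0^1J_n(\rho t)J_n(\rho t')\rho\,d\rho,
\qquad n=\nu+\ell.
\]
Differentiating $J_{n+1}(\rho t)J_{n+1}(\rho t')$ in $\rho$ gives
\begin{equation}\label{eq:nested}
P_\ell-P_{\ell+2}=e_\ell\otimes e_\ell,
\qquad e_\ell(t)=\sqrt{2(n+1)/t}\,J_{n+1}(t).
\end{equation}
Thus $P_\ell\le P_{[\ell]}$, where $[\ell]\in\{0,1\}$ is the parity of
$\ell$.

We use the following standard facts for $n\to\infty$; see
\cite[\S\S10.14, 10.19, 10.20]{DLMF}. With $b=(n/2)^{1/3}$, we have
$bJ_n(n+by)\to\Ai(-y)$ locally uniformly. Moreover,
\[
|J_n(t)|\le Cn^{-1/3}\exp\bigl(-c\,n^{-1/3}(n-t)_+\bigr),\qquad t>0,
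\]
and $n^{1/3}J_n'(t)$ obeys the same bound for $t\le n+O(n^{1/3})$. We
insert these bounds into the kernels $K_0,K_1$ and their derivatives,
and use $P_\ell\le P_{[\ell]}$. For all $h\in PW$ this gives
\begin{equation}\label{eq:trace}
\begin{aligned}
\|h_t\|_\Sp^2&\le C\e\bigl(1+\e(t-r)_+\bigr)\|h\|_2^2&&(t>0),\\
\|\partial_th_t\|_\Sp^2&\le C\e^3\|h\|_2^2&&(0<t\le r+1/\e).
\end{aligned}
\end{equation}

Let $T_\ell=P_\ell\one_{(0,r)}P_\ell$. Denote its top eigenvalue by
$\lambda_\ell$, and let $\varphi_\ell$ be a normalized real top
eigenfunction with $\varphi_\ell(r)\ge0$. Put
\[
a=\varphi_0(r)^2,\qquad
Q(h)=\lambda\|h\|_2^2-\int_B|h|^2\ge0\quad(h\in PW).
\]

\medskip\noindent\textbf{The Airy limit.}
We need an operator form of the hard-to-soft edge transition
\cite{BF}. Let $b=(\nu/2)^{1/3}$, and embed $L^2(0,\infty)$
isometrically in $L^2(\R)$ by the substitution $t=\nu+by$. Suppose that
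$(r-\nu)/b\to y_0$ and $\ell/b\to\tau$. By dominated convergence, the
rescaled kernels converge locally uniformly to
\[
\int_\tau^\infty\Ai(v-y)\Ai(v-y')\,dv.
\]
This is the kernel of a projection $\Pi_\tau$, so $P_\ell\to\Pi_\tau$
strongly. The Hilbert--Schmidt norms of $\one_{(0,r)}P_\ell$ converge
as well. Hence
\begin{equation}\label{eq:airy}
T_\ell\to\Pi_\tau\one_{(-\infty,y_0)}\Pi_\tau\ \text{ in norm},
\qquad
\sqrt b\,K_\ell(\cdot,r)\ \text{ converges in }L^2(\R).
\end{equation}

The limit operator has top eigenvalue $\mu(y_0-\tau)$, for a function
$\mu$ that increases from $0$ to $1$. The range of $\Pi_\tau$ is a de
Branges space of entire functions. Therefore $0<\mu<1$, and the range
is closed under division by zeros. If a top eigenfunction $u$ vanished
at $y_0$, testing its equation with $v=u/(y-y_0)$ would give
\[
0=\int(\mu-\one_{y<y_0})(y-y_0)|v|^2\,dy>0.
\]
So $u(y_0)\ne0$, and the top eigenvalue is simple. It follows that
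$\varphi_\ell\to u$ in $L^2$ and $\sqrt b\,\varphi_\ell(r)\to u(y_0)$,
with $u$ normalized and $u(y_0)>0$. Differentiating the eigenvalue in
$y_0$ and in $\tau$, at $\tau=0$, gives
\begin{equation}\label{eq:muprime}
\mu'(y_0)=u(y_0)^2
=\frac1{\mu(y_0)}\Bigl(\int_{-\infty}^{y_0}\Ai(-y)u(y)\,dy\Bigr)^2 .
\end{equation}

\begin{lemma}[Spectrum of the ball]\label{lem:ball}\leavevmode
\begin{enumerate}
\item[(a)] We have $\lambda=\lambda_0$, and $\psi$ has profile
$\varphi_0$. Moreover, $\lambda(\nu+by_0)\to\mu(y_0)$, $a\asymp\e$, and
$\lambda(r+k)=\lambda+ka+o(\e)$ for bounded $k$.
\item[(b)] If $\ell\ge1$ and $\e\ell\to0$, then
$\varphi_\ell(r)^2\sim a$ and $\lambda-\lambda_\ell\sim a\ell$. For all
$\ell$, $\lambda-\lambda_\ell\asymp\min(\e\ell,1)$.
\item[(c)] For $\ell\le c/\e$, we have $T_\ell\le\lambda_\ell-c$ on
$\varphi_\ell^\perp$, and
$\|\varphi_\ell-\varphi_{[\ell]}\|_2^2\le C\e\ell$.
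\item[(d)] The profile of $-\partial_t\psi$ is $\varphi_1+o(1)$ in
$L^2$.
\item[(e)] The function $\psi$ is positive and radially decreasing on
$\overline B$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may pass to sequences along which $(r-\nu)/b\to y_0$. For the
moment, let $\psi$ be the function with profile $\varphi_0$. The
profile of $-\partial_t\psi$ is
$p=\frac{d-1}{2t}\varphi_0-\varphi_0'$, and
$\|p\|_2=\|\nabla\psi\|_2\le1$. By \eqref{eq:trace}, $p$ converges
locally to $u$, hence also in $L^2$. This proves (d).

Differentiate $P(\one_B\psi)=\lambda_0\psi$ in $x_j$, and test with the
profile $\varphi_1(t)\theta_j$. We get
\[
(\lambda_0-\lambda_1)\langle p,\varphi_1\rangle
=\varphi_0(r)\varphi_1(r).
\]
Thus $\lambda_0-\lambda_1\sim a\sim\mu'(y_0)/b$. Next, put
$g_\ell=\lambda_\ell^{-1/2}\one_{(0,r)}\varphi_\ell$. The variational
principle for $\one_{(0,r)}P_\ell\one_{(0,r)}$ and \eqref{eq:nested}
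give
\[
\langle e_\ell,g_{\ell+2}\rangle^2\le\lambda_\ell-\lambda_{\ell+2}
\le\langle e_\ell,g_\ell\rangle^2 .
\]
If $\e\ell\to0$, both sides are asymptotic to $2a$ by
\eqref{eq:muprime}. Summation and $\lambda_{\ell+2}\le\lambda_\ell$
give (b). Since $d\lambda_0/dr=\varphi_0(r)^2$, we also get (a).

The gap in (c) follows from \eqref{eq:airy}. The function
$\varphi_\ell$ lies in the range of $P_{[\ell]}$, and its Rayleigh
quotient for $T_{[\ell]}$ is $\lambda_\ell$. The gap and (b) then give
the second claim in (c).

For (e), write $\psi=G(|x|^2)$, with $G$ entire of order at most $1/2$.
If $G(z)=0$, then $v=\psi/(|x|^2-z)$ belongs to $PW$. Testing the
eigenvalue equation with $v$ gives
\[
(z-r^2)Q(v)=\int(\lambda-\one_B)(|x|^2-r^2)|v|^2>0.
\]
So all zeros of $G$ lie in $(r^2,\infty)$, and Hadamard's factorization
gives (e).
\end{proof}

\section{Symmetry and an approximate inequality}\label{sec:approx}

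\begin{prop}[Approximate optimality]\label{prop:approx}
Every $\chi\in\K$ satisfies $\Lambda(\chi)\le\lambda+C\e^2$.
\end{prop}

The proof rests on four lemmas, which will be used again in
Section~\ref{sec:global}.

\begin{lemma}[Symmetry]\label{lem:sym}
Every $L^1$-local maximizer of $\Lambda_m$ on $\K$ is radial about some
point.
\end{lemma}

\begin{proof}
Let $\chi$ be a local maximizer, let $v$ be a real top eigenfunction of
$m^{1/2}\chi m^{1/2}$, and put $f=m^{1/2}v$. The function $f$ is real
analytic and tends to zero at infinity. The weight $\chi$ maximizes
$\int\chi f^2$ locally, hence globally, on the convex set $\K$. So
$\chi=\one_E$, where $E$ is a bounded superlevel set of $f^2$ and
$|E|=s$. The function $g=\one_Ef$ is a top eigenfunction of
$\one_Em\one_E$, and $E=\{g\ne0\}$. We translate so that
$\int_Ex\,dx=0$, and show that $g$ is radial.

\medskip\noindent\textbf{Step 1: sum the second variations.}
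Consider the vector fields
\[
V_i=|x|^2\partial_i-x_i\,x\cdot\nabla=|x|\,\nabla^\Sp_i,
\qquad i=1,\dots,d,
\]
where $\nabla^\Sp$ is the gradient in the angular variable. They are
tangent to the spheres centered at the origin, and
\[
\operatorname{div}V_i=-(d-1)x_i,\qquad
\sum_iV_i^2=|x|^2\Delta_\Sp .
\]
Let $\Phi_{i,\tau}$ be the flow of $V_i$, and set
\[
g_{i,\tau}(x)=g\bigl(\Phi_{i,\tau}(\kappa_i(\tau)x)\bigr),\qquad
\kappa_i(\tau)^d=\frac1s\int\one_E\circ\Phi_{i,\tau}.
\]
The set $\{g_{i,\tau}\ne0\}$ has measure $s$ and tends to $E$ in $L^1$
as $\tau\to0$. Therefore
\begin{equation}\label{eq:localmax}
\langle mg_{i,\tau},g_{i,\tau}\rangle
-\Lambda_m(\chi)\|g_{i,\tau}\|_2^2\le0
\end{equation}
for small $\tau$, with equality at $\tau=0$.

The centering gives $\kappa_i'(0)=0$. The distributions
$|x|^2\Delta_\Sp\one_E$ and $|x|^2\Delta_\Sp(g^2)$ have integral zero.
Hence $\sum_i\kappa_i''(0)=0$, and the second derivatives of
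$\|g_{i,\tau}\|_2^2$ at zero also sum to zero. The kernel of $m$ is
smooth, so we may differentiate $g_{i,\tau}$ as a compactly supported
distribution. Summing the second derivatives of \eqref{eq:localmax}, we
obtain
\begin{equation}\label{eq:second}
\mathcal H(g):=\sum_i\langle mV_ig,V_ig\rangle
+\langle m(|x|^2\Delta_\Sp g),g\rangle\le0 .
\end{equation}

\medskip\noindent\textbf{Step 2: compute the form.}
The form $\mathcal H$ is rotation invariant, so it is diagonal with
respect to an orthonormal basis of real spherical harmonics. Consider
one component $G(t)Y(\theta)$, with $Y$ normalized and of degree
$\ell$. Put $n=\nu+\ell$ and
\[
H(\rho)=|\Sp|^{1/2}\int_0^\infty G(t)J_n(\rho t)t^{\nu+1}\,dt,
\qquad\text{so that}\quad
\langle m(GY),GY\rangle=\int_0^\infty mH^2\rho\,d\rho .
\]

Extend $Y$ to a homogeneous harmonic polynomial. On $\Sp$ we have
$\nabla_i^\Sp Y=\partial_iY-\ell\theta_iY$ and
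$\theta_iY=Y_i^++\partial_iY/(2n)$, with $Y_i^+$ of degree $\ell+1$.
Also $\sum_i\|\partial_iY\|_\Sp^2=2n\ell$. It follows that the
components of $\nabla^\Sp Y$ of degrees $\ell\mp1$ have squared norms
\[
(n^2-\nu^2)\,\frac{n\pm\nu}{2n}.
\]
In degrees $\ell\mp1$, the transform of $tG$ is $nH/\rho\pm H'$. In
degree $\ell$, the transform of $-t^2G$ is $H''+H'/\rho-n^2H/\rho^2$.
Since $-\Delta_\Sp Y=(n^2-\nu^2)Y$, we find
\begin{align*}
\mathcal H(GY)
&=(n^2-\nu^2)\int_0^\infty m\,(\rho HH'+\nu H^2)'\,d\rho\\
&=\frac{n^2-\nu^2}2\int_0^\infty(-m')\rho^{1-2\nu}
(\rho^{2\nu}H^2)'\,d\rho .
\end{align*}
Our multiplier satisfies $-m'\rho^{1-2\nu}=2\nu e^{-\gamma}m$. One more
integration by parts gives
\[
\mathcal H(GY)=\nu e^{-\gamma}(n^2-\nu^2)
\int_0^\infty(-m')\rho^{2\nu}H^2\,d\rho .
\]
This vanishes for $\ell=0$, and is positive for $\ell\ge1$ unless
$G=0$. By \eqref{eq:second}, $g$ is radial.
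\end{proof}

\begin{lemma}[Changing the multiplier]\label{lem:smooth}
Every $\chi\in\K$ satisfies $|\Lambda(\chi)-\Lambda_m(\chi)|\le C\e^2$.
\end{lemma}

\begin{proof}
Let $g=\sqrt\chi\,v$ with $\|v\|_2=1$. We must show that
$|\langle(m-P)g,g\rangle|\le C\e^2$. The reason is that the
distribution of $|\xi|^2$ under $|\widehat g|^2$ is smooth at the scale
$\e^2$.

\medskip\noindent\textbf{Step 1: the heat flow at complex times.}
Put
\[
\frac1p=\frac{1+\e}2,\qquad\frac1q=\frac{1-\e}2,\qquad
\beta=\frac{\e d}2,\qquad z=\beta+iT .
\]
Lieb's theorem \cite{Lieb} says that, for $1<p\le q<\infty$, the
$L^p\to L^q$ norm of an operator with a centered complex Gaussian
kernel is the supremum over centered complex Gaussian functions. By
Minkowski's inequality, the norm of $e^{z\Delta}$ on $\R^d$ is at most
$\Gamma^d$, where $\Gamma$ is its norm on $\R$. Testing with
$e^{-x^2/4\zeta}$, where $u=\operatorname{Re}\zeta>0$, we get
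\[
\Gamma^2=(4\pi)^{-\e}\,\frac{p^{1/p}}{q^{1/q}}\,
\sup_\zeta\ \frac{u^{1/q}}{(u+\beta)^{1/p}}
\Bigl(\frac{|\zeta||\zeta+z|}{u(u+\beta)}\Bigr)^{-\e}.
\]

Here $p^{1/p}q^{-1/q}=(2/e)^\e e^{O(\e^3)}$. Let $U=u+\beta/2$ and
$\eta=\beta/(2U)$. The last bracket is at least
$(1+T^2/4U^2)^{1/2}$, because
$|\operatorname{Im}\zeta|+|\operatorname{Im}(\zeta+z)|\ge|T|$.
Moreover,
\[
\log\frac{u^{1/q}}{(u+\beta)^{1/p}}
=-\e\log U-\eta+\int_0^\eta\frac{y(\e-y)}{1-y^2}\,dy
\le-\e\log U-\eta+\e^3 .
\]
Writing $U=yd/4$, we have $\eta=\e/y$ and
$e^{2/y-2}(y^2+4T^2/d^2)\ge1+T^2/(2d^2)$. Therefore
\[
\Gamma^2\le e^{O(\e^3)}\Bigl(\frac2{\pi e^2d}\Bigr)^\e
\Bigl(1+\frac{T^2}{2d^2}\Bigr)^{-\e/2}.
\]
H\"older's inequality gives $\|g\|_p^2\le s^\e$, and
$s\le(2\pi er^2/d)^{d/2}$. Since $d\e^3=1$,
\begin{equation}\label{eq:heat}
e^\beta|\langle e^{z\Delta}g,g\rangle|
\le C\Bigl(\frac{2r}d\Bigr)^{\e d}
\Bigl(1+\frac{T^2}{2d^2}\Bigr)^{-\e d/4}
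\le\frac C{(1+\e^4T^2)^2}.
\end{equation}

\medskip\noindent\textbf{Step 2: average the cutoff.}
Let $D(y)$ be the density of $y=|\xi|^2$ under $|\widehat g|^2d\xi$.
The left side of \eqref{eq:heat} is the modulus of
$\int e^{-iTy}e^{-\beta(y-1)}D(y)\,dy$. Fourier inversion gives
$D\le C\e^{-2}$ and $|D'|\le C\e^{-4}$ for $y\le1+3\e^2$. Hence the
function
\[
N(Z)=\int_{|\xi|^{2\nu}<e^Z}|\widehat g|^2\,d\xi
=\int_0^{e^{Z/\nu}}D(y)\,dy
\]
satisfies $|N'|\le C\e$ and $|N''|\le C\e^2$ for $Z\le1/\e$. As
$0\le N\le1$, it follows that
\[
|N(Z)-N(0)-N'(0)Z|\le C\e^2Z^2\qquad\text{for all }Z\in\R.
\]
Now let $Z=\gamma+\log X$, where $X$ is a standard exponential random
variable. Then $\mathbb EZ=0$, $\mathbb EZ^2<\infty$,
$\mathbb EN(Z)=\langle mg,g\rangle$ and $N(0)=\langle Pg,g\rangle$.
Taking expectations finishes the proof.
\end{proof}

\begin{lemma}[Radial weights]\label{lem:radial}
If $\chi\in\K$ is radial and $\mathcal A=\|\chi-\one_B\|_1/s$, then
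\[
\Lambda(\chi)\le\lambda-c\e\mathcal A^2+C\e^2 .
\]
\end{lemma}

\begin{proof}
Let $f\in PW$ be normalized, and put $p(t)=\|f_t\|_\Sp^2$. By
\eqref{eq:trace}, $p(t)\le p(r)+C\e^2(t-r)$ for $t>r$, and
$p(t)\ge p(r)-C\e^2(r-t)$ for $t<r$. Since $t-r\le w$ and
$w(2-w)\le1$, we get
\begin{align*}
p&\le p(r)w-p(r)(w-1)+C\e^2w&&(t>r),\\
p&\ge p(r)w+p(r)w(1-w)-C\e^2(r-t)w&&(t<r).
\end{align*}
We integrate against $\chi-\one_B$, using $\int(\chi-\one_B)w\,dt\le0$:
\begin{align*}
\int(\chi-\one_B)|f|^2\,dx
&\le-cp(r)\int|\chi-\one_B|\min(1,|t-r|)\,w\,dt+C\e^2\\
&\le-cp(r)\mathcal A^2+C\e^2 .
\end{align*}
This suffices if $p(r)\ge a/4$. Otherwise \eqref{eq:trace} shows that
the component of $f$ orthogonal to $\psi$ has norm at least $c$. Then
$Q(f)\ge c\e$ by Lemma~\ref{lem:ball}, which suffices because
$\mathcal A\le2$.
\end{proof}

Let $S(s')$ be the supremum of $\Lambda_m$ over weights $0\le\chi\le1$
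of mass at most $s'$. For $0\le\delta<1$, define
\[
\K_\delta=\Bigl\{\chi\in\K:\ \int_{B+x}\chi\le(1-\delta)s
\ \text{ for all }x\Bigr\}.
\]
Thus $\K_0=\K$. The next lemma holds for every $s>0$.

\begin{lemma}[Existence]\label{lem:exist}
If $M=\sup_{\K_\delta}\Lambda_m>S(2s/3)$, then the supremum is attained.
\end{lemma}

\begin{proof}
Let $m_R$ be the multiplier whose kernel is that of $m$ times
$\prod_j(1-|x_j|/R)_+$. Then $\eta_R=\|m-m_R\|_\infty\to0$ as
$R\to\infty$. The quantity $\langle m_Rg,g\rangle$ is the average of
$\sum_I\langle m\one_Ig,\one_Ig\rangle$ over all translates of a grid
of cubes $I$ of side $R$. Hence
$\Lambda_m(\chi)\le\sup_I\Lambda_m(\chi\one_I)+\eta_R$.

Take a maximizing sequence $\chi_j$, and choose $R_0$ such that
$2\eta_R<M-S(2s/3)$ for $R\ge R_0$. For such $R$ and large $j$, there
is a cube $I_{j,R}$ with
$\Lambda_m(\chi_j\one_{I_{j,R}})\ge M-2\eta_R$. It carries mass greater
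than $2s/3$, so it meets $I_{j,R_0}$. Translate $\chi_j$ so that
$I_{j,R_0}$ is centered at the origin. Then $I_{j,R}$ lies in a ball
$D_R$ independent of $j$.

Let $\chi\in\K_\delta$ be a weak-$*$ limit of a subsequence. Since
$\one_{D_R}m^{1/2}$ is compact, the operators
$m^{1/2}\chi_j\one_{D_R}m^{1/2}$ converge in norm. Thus
$\Lambda_m(\chi)\ge M-2\eta_R$ for every $R\ge R_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
Since $S(s')\to0$ as $s'\to0$, there is $s'=(2/3)^js$ with
$S(s)=S(s')>S(2s'/3)$. Lemma~\ref{lem:exist}, applied with $s'$ and
$\delta=0$, gives a maximizer of $\Lambda_m$ on $\K$. By
Lemma~\ref{lem:sym} it is radial after a translation. Now apply
Lemmas~\ref{lem:smooth} and~\ref{lem:radial}.
\end{proof}

\section{The local estimate}\label{sec:local}

\begin{prop}[Local stability]\label{prop:local}
There are $\delta_0,c>0$ such that the following holds for large $d$.
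If $\chi\in\K$, $\|\chi-\one_B\|_1\le\delta_0s$, and $f\in PW$ is
normalized, then for some $x$
\[
\lambda-\int\chi|f|^2
\ge c\e\Bigl(\frac{\|\chi-\one_{B+x}\|_1^2}{s^2}+d_x(f)^2\Bigr).
\]
\end{prop}

The spectral gap of the ball is only of order $\e$, while a set of
volume $\delta_0s$ can hold a fixed share of the energy. The part of
$\chi$ outside $B$ is therefore not a small perturbation in operator
norm, and we treat it first.

Call $\omega$ a \emph{$\delta$-weight} if $0\le\omega\le\one_{B^c}$ and
$\int\omega\le\delta s$, where $\delta\le1$. Put
\[
Q_\omega(h)=Q(h)-\int\omega|h|^2,\qquad
\overline\omega(t)=\int_\Sp\omega(t\theta)\,d\sigma .
\]
Then $\int\overline\omega w\,dt\le\delta$, and H\"older's inequality
gives
\begin{equation}\label{eq:holder}
\int_r^\infty\overline\omega^{\,\beta}\bigl(1+\e(t-r)\bigr)\,dt
\le C\delta^\beta/\beta,\qquad \e/4\le\beta\le1/2 .
\end{equation}

\begin{lemma}[Low degrees]\label{lem:low}
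Let $\omega$ be a $\delta$-weight, let $h\in PW$, and let
$1\le n\le1/\e$. Suppose that $v$ has only harmonic degrees at most
$n$, and that $\|v_t\|_\Sp^2\le V^2\e(1+\e(t-r))$ for $t>r$. Then
\[
\int\omega|h||v|\le C\e\,n\,\delta^{1/(2n+2)}V\|h\|_2 .
\]
\end{lemma}

\begin{proof}
The Poisson semigroup $\sum Y_\ell\mapsto\sum\rho^\ell Y_\ell$ is a
contraction from $L^2(\sigma)$ to $L^q(\sigma)$ when $q\ge2$ and
$\rho^2\le1/(q-1)$ \cite{Beckner}. With $q=2+2/n$, this gives
$\|v_t\|_{L^q(\sigma)}\le e\|v_t\|_\Sp$. Apply H\"older's inequality on
each sphere, with exponents $2n+2$, $2$ and $q$. Then use
\eqref{eq:trace} and \eqref{eq:holder}.
\end{proof}

\begin{lemma}[High degrees]\label{lem:high}
For every $M\ge1$ there are $L$ and $\delta>0$ such that, for large
$d$,
\[
Q_\omega(h)\ge M\e\|h\|_2^2
\]
whenever $\omega$ is a $\delta$-weight and $h\in PW$ has only harmonic
degrees greater than $L$.
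\end{lemma}

\begin{proof}
Otherwise there are sequences $d\to\infty$, $L\to\infty$ and
$\delta\to0$, with corresponding weights $\omega$ and real normalized
functions $h$, such that $Q_\omega(h)\le M\e$. We may assume that
$(r-\nu)/b$ converges. We first prove that
\begin{equation}\label{eq:singular}
\|h_r\|_{L^1(\sigma)}=o(\sqrt\e).
\end{equation}

\medskip\noindent\textbf{Step 1: choose a test function.}
The weight $\one_B+\omega$ has the mass of a ball of radius $r+o(1)$.
Proposition~\ref{prop:approx} and Lemma~\ref{lem:ball}(a) show that the
form $q=Q_\omega+\e\|\cdot\|_2^2$ is eventually nonnegative on $PW$.
Also $q(h)\le2M\e$.

Let $\zeta=\operatorname{sign}h_r=\sum_\ell\zeta_\ell$. Then
$\|h_r\|_{L^1(\sigma)}=\langle h,F\rangle$, where $F$ has profile
$\sum_\ell K_\ell(\cdot,r)\zeta_\ell$. Fix a large $N$ and a small
$\eta>0$. Choose a continuous function $0\le\vartheta\le1$ that equals
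$1$ on $[0,\eta]$ and $0$ on $[2\eta,\infty)$, and put
$\vartheta_\ell=\vartheta(\e\ell)$. Let $v\in PW$ have profile
$\sum_\ell v_\ell\zeta_\ell$, where
\[
v_\ell=\frac{\vartheta_\ell\,\varphi_\ell}{\sqrt a\,(\ell+N)}+R_\ell,
\qquad
R_\ell=(\lambda-T_\ell)^{-1}
\bigl(K_\ell(\cdot,r)-\vartheta_\ell\varphi_\ell(r)\varphi_\ell\bigr).
\]
When $\vartheta_\ell=1$, the last bracket is orthogonal to
$\varphi_\ell$, and the inverse is taken on $\varphi_\ell^\perp$. By
Lemma~\ref{lem:ball} and \eqref{eq:trace},
$\|R_\ell\|_2\le C_\eta\sqrt\e$.

We have
\[
(\lambda-T_\ell)v_\ell-K_\ell(\cdot,r)
=\vartheta_\ell\Bigl(\frac{\lambda-\lambda_\ell}{\sqrt a\,(\ell+N)}
-\varphi_\ell(r)\Bigr)\varphi_\ell .
\]
Only degrees $\ell>L$ occur in $h$, and $L\to\infty$. So
Lemma~\ref{lem:ball}(b) gives
\[
\limsup\e^{-1/2}|Q(h,v)-\langle h,F\rangle|\le\iota(\eta),
\]
where $\iota(\eta)\to0$ as $\eta\to0$. In the same way,
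$q(v)\le C/N+o(1)$ and $\e\langle h,v\rangle=o(\sqrt\e)$. Now
$Q(h,v)=q(h,v)-\e\langle h,v\rangle+\int\omega hv$. The Cauchy--Schwarz
inequality for $q$ yields
\begin{equation}\label{eq:reduce}
\limsup\frac{\|h_r\|_{L^1(\sigma)}}{\sqrt\e}
\le\iota(\eta)+C\sqrt{M/N}
+\limsup\frac1{\sqrt\e}\Bigl|\int\omega hv\Bigr| .
\end{equation}

\medskip\noindent\textbf{Step 2: estimate the last integral.}
Decompose
\[
v_\ell=\frac{\varphi_{[\ell]}}{\sqrt a\,(\ell+N)}
+\frac{\vartheta_\ell(\varphi_\ell-\varphi_{[\ell]})}{\sqrt a\,(\ell+N)}
+\sqrt\e\,z_\ell,
\qquad
\sqrt\e\,z_\ell=R_\ell
-\frac{(1-\vartheta_\ell)\varphi_{[\ell]}}{\sqrt a\,(\ell+N)} .
\]

For the first term, recall that the Poisson semigroup is a contraction
on $L^\infty(\sigma)$. Since
$1/(\ell+N)=\int_0^1\rho^{\ell+N-1}d\rho$, the even and odd parts of
$\sum_\ell\zeta_\ell/(\ell+N)$ are bounded by $1$. By \eqref{eq:trace}
and \eqref{eq:holder} with $\beta=1/2$, this term contributes at most
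$C\sqrt{\e\delta}=o(\sqrt\e)$ to the integral.

The second term vanishes for $\ell\le1$. Split it into dyadic blocks
$n/2<\ell\le n$, with $n\le4\eta/\e$. The function
$\varphi_\ell-\varphi_{[\ell]}$ lies in the range of $P_{[\ell]}$, so it
obeys the first bound in \eqref{eq:trace}. By Lemma~\ref{lem:ball}(c),
each block satisfies the hypothesis of Lemma~\ref{lem:low} with
$V=Cn^{-1/2}$. The blocks together contribute at most
$C\e\sum_n n^{1/2}\le C\sqrt{\e\eta}$.

For the third term we use the variable $y$. By \eqref{eq:airy} and the
convergence of the eigenfunctions, $z_\ell$ converges in $L^2(\R)$
whenever $\e\ell$ converges, to a limit depending only on
$\lim\e\ell$. By \eqref{eq:nested} and the decay of the Airy kernel,
$z_\ell\to0$ whenever $\e\ell\to\infty$. Hence
$\sup_\ell\|z_\ell-z(\e\ell)\|_2\to0$ for a continuous function
$z:[0,\infty)\to L^2(\R)$ that vanishes at infinity. By the
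Stone--Weierstrass theorem, there are finitely many $b_j\in L^2(\R)$
with
\[
\sup_{\tau\ge0}\Bigl\|z(\tau)-\sum_{j\ge1}e^{-j\tau}b_j\Bigr\|_2\le\eta .
\]
Each function $\sum_\ell e^{-j\e\ell}\zeta_\ell$ is a Poisson integral
of $\zeta$, so it is bounded by $1$. Up to an error of norm
$\eta+o(1)$, the sum $\sum_\ell z_\ell\zeta_\ell$ is therefore dominated
by the fixed function $\sum_j|b_j(y)|$. Since $\overline\omega\le1$ and
$\int\overline\omega\,dy\to0$, we have
$\int\overline\omega\,(\sum_j|b_j|)^2dy\to0$. The third term thus
contributes at most $(\eta+o(1))\sqrt\e$.

Letting $\eta\to0$ and $N\to\infty$ in \eqref{eq:reduce} proves
\eqref{eq:singular}.

\medskip\noindent\textbf{Step 3: remove most of a shell.}
By \eqref{eq:singular} and Chebyshev's inequality, there are sets
$\Omega\subset\Sp$ with $\sigma(\Omega)\to0$ and
$\|\one_{\Omega^c}h_r\|_\Sp^2=o(\e)$. Fix $k>1$, and let
\[
U=\{t\theta:\ r-k<t<r,\ \theta\notin\Omega\}.
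\]
By \eqref{eq:trace}, $\int_Uh^2=o(\e)$. The weight
$\one_{B\setminus U}+\omega$ has mass at most $|B_{r-k}|+o(s)$, which is
eventually less than $|B_{r-k+1}|$. Proposition~\ref{prop:approx} for
this smaller radius gives
\[
Q_\omega(h)\ge\lambda-\lambda(r-k+1)-o(\e)=(k-1)a-o(\e).
\]
For $k$ large, this contradicts $Q_\omega(h)\le M\e$.
\end{proof}

\begin{lemma}[Coercivity]\label{lem:coercive}
There are $\delta_1,c>0$ such that, for large $d$, every
$\delta_1$-weight $\omega$ and every $h\in PW$ satisfy
\begin{align}
Q_\omega(h)&\ge c\e\|h\|_2^2&&\text{if }h\perp\psi,\label{eq:c1}\\
Q_\omega(h)&\ge\tfrac32\|h_r\|_\Sp^2+c\e\|h\|_2^2
&&\text{if }h\perp\psi,\partial_1\psi,\dots,\partial_d\psi.\label{eq:c2}
\end{align}
\end{lemma}

\begin{proof}
Write $h=h'+h''$, where $h'$ contains the degrees at most $L$. By
Lemma~\ref{lem:high} and \eqref{eq:trace}, we can fix $L$ so that
$Q_\omega(h'')\ge\frac32\|h''_r\|_\Sp^2+\e\|h''\|_2^2$ for small
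$\delta_1$.

We claim that both estimates hold for $h'$ with $Q$ in place of
$Q_\omega$. For \eqref{eq:c1} this is Lemma~\ref{lem:ball}(b),(c). For
\eqref{eq:c2}, write the component of degree $\ell$ as
$\varphi_\ell Y+g$, with $g$ orthogonal to $\varphi_\ell$ in the
variable $t$. If $2\le\ell\le L$, it contributes at least
$(2-o(1))a\|Y\|_\Sp^2+c\|g\|_2^2$ to $Q$. It contributes at most
$\frac76a\|Y\|_\Sp^2+C\e\|g\|_2^2$ to $\|h'_r\|_\Sp^2$. If $\ell\le1$,
orthogonality and Lemma~\ref{lem:ball}(d) give
$\|Y\|_\Sp=o(\|g\|_2)$, so the term $c\|g\|_2^2$ dominates. This proves
the claim.

The forms $Q(h)$ and $\|h_r\|_\Sp^2$ do not couple different degrees.
Finally, Lemma~\ref{lem:low} gives
\[
\int\omega\bigl(|h'|^2+2|h'||h''|\bigr)
\le CL\,\delta_1^{1/(2L+2)}\e\|h\|_2^2,
\]
and this is absorbed when $\delta_1$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Put $\Delta=\lambda-\int\chi|f|^2$ and $\omega=\chi\one_{B^c}$. After a
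change of phase, $f=\kappa\psi+h$ with $\kappa\ge0$ and $h\perp\psi$.
Since $Q(f)=Q(h)$,
\begin{equation}\label{eq:decomp}
\Delta=Q_\omega(h)+\int_B(1-\chi)|f|^2
-\int\omega\bigl(\kappa^2\psi^2+2\kappa\psi\operatorname{Re}h\bigr).
\end{equation}

\medskip\noindent\textbf{Step 1: choose the center.}
By \eqref{eq:c1} and Lemma~\ref{lem:low},
$\Delta\ge c\e\|h\|_2^2-C\e\delta_0^{1/4}$. If
$\Delta\ge\e\delta_0^{1/4}$, there is nothing to prove. Otherwise
$d_0(f)^2\le C\delta_0^{1/4}$. Choose $x$ minimizing $d_x(f)$. Then
\[
\Bigl|\int|\widehat\psi(\xi)|^2e^{ix\cdot\xi}\,d\xi\Bigr|
\ge1-C\delta_0^{1/4}.
\]
The density of $\sqrt d\,\theta_1$ under $\sigma$ is bounded below on
$[-1,1]$, uniformly in $d$. Hence
$|\int\cos(t\theta_1)\,d\sigma|\le1-c\min(1,t^2/d)$. Since
$\|\nabla\psi\|_2\to1$, most of the mass of $|\widehat\psi|^2$ lies in
$\{|\xi|\ge1/2\}$. It follows that $|x|^2\le Cd\,\delta_0^{1/4}$, and so
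\[
|B\triangle(B+x)|\le C\frac{|x|\sqrt d}r\,s\le C\delta_0^{1/8}s .
\]

We fix $\delta_0$ small, move $x$ to the origin, and redefine $\omega$
accordingly. It is then a $\delta_1$-weight. After a change of phase,
\[
f=\kappa(\psi+h+ig),\qquad\kappa\ge\tfrac12,
\]
where $h,g$ are real and orthogonal to $\psi$. The choice of $x$ gives
$h\perp\partial_j\psi$ for all $j$. Also
$d_0(f)^2\le2(\|h\|_2^2+\|g\|_2^2)$. From \eqref{eq:decomp} and
Lemma~\ref{lem:coercive},
\begin{equation}\label{eq:withX}
\kappa^{-2}\Delta\ge\tfrac32\|h_r\|_\Sp^2
+c\e\bigl(\|h\|_2^2+\|g\|_2^2\bigr)-X,
\end{equation}
where
\[
X=\int\omega(\psi^2+2\psi h)-\int_B(1-\chi)(\psi+h)^2 .
\]

\medskip\noindent\textbf{Step 2: use the volume constraint.}
Let $\alpha$ be the value of $\psi^2$ on $\partial B$, so that
$\alpha s=ar/d$. Let $0\le\tau\le1/20$. Since
$\int\omega\le\int_B(1-\chi)$,
\begin{equation}\label{eq:X}
X+\tau\alpha\|\chi-\one_B\|_1
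\le\int_{B^c}\bigl(\psi^2+2\psi h-(1-\tau)\alpha\bigr)_+
+\int_B\bigl((1+\tau)\alpha-(\psi+h)^2\bigr)_+ .
\end{equation}
Put $W=\alpha/\psi^2=aw/\varphi_0^2$, and fix a large $k$.

\medskip\noindent\textbf{Step 2.1: the layer $|t-r|\le k$.}
On this layer, \eqref{eq:trace} gives $\varphi_0^2=(1+o(1))a$ and
$(\log W)'=2+o(1)$. Also $W(r)=1$. Let $p_\pm(\theta)$ be the supremum
of $(h/\psi)_\pm$ over the part of the ray in direction $\theta$ that
lies in the layer. Again by \eqref{eq:trace},
\[
a\bigl(\|p_+\|_\Sp^2+\|p_-\|_\Sp^2\bigr)
\le\|h_r\|_\Sp^2+o(\e)\|h\|_2^2 .
\]
We use $W$ as the variable on each ray. Up to a factor $1+o(1)$, the
contributions of the ray to the two integrals in \eqref{eq:X} are at
most
\begin{align*}
\frac a2\int_1^\infty\bigl(1+2p_+-(1-\tau)W\bigr)_+\frac{dW}W
&\le\frac{a(p_++\tau/2)^2}{1-\tau},\\
\frac a2\int_0^1\bigl((1+\tau)W-(1-p_-)_+^2\bigr)_+\frac{dW}W
&\le a(p_-+\tau/2)^2 .
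\end{align*}
The second bound follows from $1-u^2+2u^2\log u\le2(1-u)^2$, applied to
$u=(1-p_-)_+/\sqrt{1+\tau}\in[0,1]$. The layer therefore contributes at
most
\[
\tfrac54\|h_r\|_\Sp^2+Ca\tau^2+o(\e)\|h\|_2^2 .
\]

\medskip\noindent\textbf{Step 2.2: outside the layer.}
For $t>r+k$, we have $W\ge cw/(1+\e(t-r))\ge4$. The first integrand in
\eqref{eq:X} is then at most $(2\psi h-\alpha/2)_+\le2h^2/W$.

For $r-c/\e\le t\le r$, \eqref{eq:trace} gives $W\le4w\le4e^{t-r}$.
Moreover, $W$ increases on $(0,r)$ by Lemma~\ref{lem:ball}(e). Thus
$W\le1/8$ for $t<r-k$, and $\int_0^{r-k}W\,dt\le4e^{-k}+o(1)$. In this
region the second integrand vanishes unless $|h|\ge\psi/2$, so it is at
most $8Wh^2$.

By \eqref{eq:trace}, the two regions together contribute at most
$(Ce^{-k}+o(1))\e\|h\|_2^2$.

\medskip\noindent\textbf{Step 3: conclude.}
Take $k$ large and then $d$ large. From \eqref{eq:withX} and
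\eqref{eq:X},
\[
\kappa^{-2}\Delta\ge c\e\bigl(\|h\|_2^2+\|g\|_2^2\bigr)
+\frac{ar}d\,\tau\,\frac{\|\chi-\one_B\|_1}s-Ca\tau^2 .
\]
Choosing $\tau$ to be a small multiple of $\|\chi-\one_B\|_1/s$ proves
the proposition.
\end{proof}

\section{From local to global stability}\label{sec:global}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\delta=\delta_0/2$, with $\delta_0$ from
Proposition~\ref{prop:local}.

\medskip\noindent\textbf{Step 1: weights far from all balls.}
We claim that
\begin{equation}\label{eq:far}
M:=\sup_{\K_\delta}\Lambda_m\le\lambda-c\e .
\end{equation}
The ball of volume $2s/3$ has radius $r-\frac12\log\frac32+o(1)$.
Proposition~\ref{prop:approx}, Lemma~\ref{lem:smooth} and
Lemma~\ref{lem:ball}(a) give $S(2s/3)\le\lambda-c\e$. We may therefore
assume that $M>S(2s/3)$. By Lemma~\ref{lem:exist}, $M=\Lambda_m(\chi)$
for some $\chi\in\K_\delta$. This weight satisfies
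$\|\chi-\one_{B+x}\|_1\ge\delta s$ for every $x$.

The overlap $\int_{B+x}\chi$ is continuous in $x$ and vanishes at
infinity, so it attains its maximum. If the maximum equals
$(1-\delta)s$, then $\|\chi-\one_{B+x}\|_1\le\delta_0s$ for some $x$.
Proposition~\ref{prop:local} then gives
$\Lambda(\chi)\le\lambda-c\e\delta^2$.

If the maximum is smaller, then $\K_\delta$ contains an
$L^1$-neighborhood of $\chi$ in $\K$. By Lemma~\ref{lem:sym}, $\chi$ is
radial about some point. Lemma~\ref{lem:radial} then gives
$\Lambda(\chi)\le\lambda-c\e\delta^2+C\e^2$.

In both cases, Lemma~\ref{lem:smooth} yields \eqref{eq:far} for large
$d$.

\medskip\noindent\textbf{Step 2: arbitrary sets.}
Let $|E|=s$. If $|E\triangle(B+x)|\le\delta_0s$ for some $x$, then
\eqref{eq:main} is Proposition~\ref{prop:local}. Otherwise
$\one_E\in\K_\delta$, and \eqref{eq:far} and Lemma~\ref{lem:smooth} give
$\Delta(f,E)\ge c\e$. The left side of \eqref{eq:main} is at most $6$,
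so \eqref{eq:main} holds in this case too. Inequality \eqref{eq:FK} and
its equality cases follow from \eqref{eq:main}.
\end{proof}

\section{The exponent and the dependence on the dimension}
\label{sec:sharp}

Let $\psi_2\in PW$ have profile $\varphi_2Y$, where $Y$ is a normalized
real spherical harmonic of degree two. For $0<\eta<1$, set
$f=\sqrt{1-\eta^2}\,\psi+\eta\psi_2$. Then
\[
\Delta(f,B)=(\lambda-\lambda_2)\eta^2 .
\]
The function $\psi_2$ is orthogonal to $\psi$ and to all
$\partial_j\psi$. Hence $\inf_xd_x(f)^2\sim\eta^2$ as $\eta\to0$ with
$d$ fixed. The power $2$ of $d_x(f)$ in \eqref{eq:main} therefore
cannot be lowered. Moreover, any admissible constant in front of
$\Delta(f,E)$ is at least $(\lambda-\lambda_2)^{-1}$, which is
comparable to $d^{1/3}$ by Lemma~\ref{lem:ball}(b).

\end{document}
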